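\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\cH}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\tl}{\triangleleft}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Non-perfect representations]
{Vertex operators for non-perfect representations of quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum $Z$-algebras, vertex operators, Kirillov--Reshetikhin
modules, spin chains}
\subjclass{Primary: 17B37; Secondary: 82B23}

\begin{abstract}
We construct unitary vertex operators for every Kirillov--Reshetikhin
module, perfect or not, of an untwisted quantum affine algebra. For all
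$0<q<1$ their traces are the correlation functions of a ground state of the
associated infinite spin chain, and they give its exact energy per site.
\end{abstract}

\maketitle

\section{Introduction}

A main reason for realizing representations of quantum affine algebras by
vertex operators is to solve lattice models. In the method of Jimbo, Miwa
and their collaborators \cite{JM, I}, half of a spin chain with site space
$W$ is replaced by a highest weight module. A Frenkel--Reshetikhin
intertwiner \cite{FR} $V(\lambda)\to V(\mu)\ot W$ splits off one site, and
correlation functions become traces. This intertwiner must be invertible,
so the method was formulated for modules with a perfect crystal
\cite{KMN, DJO}.

Level one modules were realized in \cite{FJ} for the simply laced types.
Jing treated $G_2^{(1)}$ in \cite{J1}, and $F_4^{(1)}$ in \cite{J2} by
quantum $Z$-algebras. However, the smallest modules of these two algebras,
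of dimensions $7$ and $26$, are not perfect. The same is true of the vector
module of $C_n^{(1)}$ and the spin module of $B_n^{(1)}$. So the method does
not apply to the basic models of these types, such as Kuniba's $G_2$ model
\cite{Ku}. The closest earlier work is that of Hatayama, Koga, Kuniba, Okado
and Takagi \cite{HKKOT}. They showed that at $q=0$ the paths of a
non-perfect crystal form a sum, in general infinite, of highest weight
crystals, and they computed it for a family of type $C_n^{(1)}$. There are
also Bethe ansatz calculations; see \cite{M} for the isotropic $G_2$ chain.

In this paper we remove the perfectness assumption. For every untwisted
type, every Kirillov--Reshetikhin module and every $0<q<1$ we construct
unitary vertex operators obeying the $R$-matrix exchange relation. We prove
that their traces define a ground state and we compute its energy. Modules
of integral level belong to the original setting of the method and occur
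here as a first step. The new construction concerns fractional level. There
the half chain is a reducible module, whose multiplicity spaces come from a
coset of the type $A$ subalgebra generated by the short simple roots.

We use two operations on quantum $Z$-algebras. One adjoins the long roots at
level one, in the spirit of \cite{GNOS, BT, J1, J2}. The other interchanges
the positive and negative $Z$-operators. Both preserve the connection
matrices of vertex operators up to a scalar, and hence carry the solution of
one model to a solution of another. Traces of these two facts are visible in
the relation between the level one $G_2$ face model and hard hexagons
\cite{KS}, and in the bijection of paths in \cite{HKKOT}.

Section two collects what we need about quantum affine algebras and their
modules. Section three defines the chain and states the result, Theorem
\ref{T:main}. Section four contains the construction and the proof.

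\section{Quantum affine algebra $U_q(\widehat\g)$}

Let $\g$ be a simple Lie algebra with simple roots $\alpha_i$, fundamental
weights $\varpi_i$, weight and root lattices $P$ and $Q$, dual Coxeter
number $h^\vee$ and lacing number $r\in\{1,2,3\}$. Long roots have square
length $2$. Fix $0<q<1$ and put
\[
b_{ij}=(\alpha_i|\alpha_j),\quad d_i=b_{ii}/2,\quad q_i=q^{d_i},\quad
v=q^{1/r},\quad [x]=\frac{q^x-q^{-x}}{q-q^{-1}} .
\]
Let $U=U_q(\widehat\g)$, without the degree operator. It has Chevalley
generators $e_i,f_i,K_i$ (including $i=0$, with $d_0=1$), antipode $S$, and
\[
\Delta e_i=e_i\ot1+K_i\ot e_i,\quad
\Delta f_i=f_i\ot K_i^{-1}+1\ot f_i,\quad
e_i^*=q_iK_if_i,\quad K_i^*=K_i .
\]
All modules are of type $1$. A module is \emph{unitary} if it has a positive
definite Hermitian form for which $*$ is the adjoint. Tensor products of
unitary modules are unitary.

We take the Drinfeld generators from \cite{B}, with $a_{in}=[d_i]h_{in}$ and
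$x_i^\pm(z)=\sum_n x^\pm_{in}z^{-n}$. On a module of level $\ell$ we have
$\gamma^{1/2}=q^{\ell/2}$. Besides the weight relations and the Serre
relations, the defining relations are
\begin{gather}
[a_{in},a_{jm}]=\delta_{n,-m}\frac{[b_{ij}n][\ell n]}n,\qquad
[a_{in},x_j^\pm(w)]=\pm\frac{[b_{ij}n]}n\gamma^{\mp|n|/2}w^nx_j^\pm(w),
\label{E:heis}\\
(z-q^{\pm b_{ij}}w)x_i^\pm(z)x_j^\pm(w)
=(q^{\pm b_{ij}}z-w)x_j^\pm(w)x_i^\pm(z),\label{E:quad}\\
[x_i^+(z),x_j^-(w)]=\frac{\delta_{ij}}{q_i-q_i^{-1}}
\Big(\delta\big(\tfrac{\gamma w}z\big)\psi^+_i(\gamma^{1/2}w)
-\delta\big(\tfrac{w}{\gamma z}\big)\psi^-_i(\gamma^{-1/2}w)\Big),
\label{E:comm}
\end{gather}
where $\psi_i^\pm(w)=K_i^{\pm1}
\exp(\pm(q-q^{-1})\sum_{n>0}a_{i,\pm n}w^{\mp n})$.
Let $N^+$ be the subalgebra generated by $\gamma^{\pm1/2}$ and the
$x^+_{in}$. By \cite[Prop.~5.3]{B}, \cite{BCP} and \cite[\S7]{D},
\begin{equation}\label{E:cop}
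\begin{gathered}
\Delta(N^+)\subset U\ot N^+,\qquad
\Delta x^-_{i1}\equiv x^-_{i1}\ot\gamma^{-1}K_i+1\ot x^-_{i1},\\
\Delta a_{in}\equiv a_{in}\ot\gamma^{-|n|/2}+\gamma^{|n|/2}\ot a_{in},
\end{gathered}
\end{equation}
where the congruences are modulo $\sum_{j,m}U\ot x^+_{jm}U$.

A \emph{positive energy module} is an integrable module $V$ of level
$\ell\ge1$ with a real grading operator $D$ such that $e_0$ has degree $-1$,
$f_0$ has degree $1$, the other Chevalley generators have degree $0$, and
every subspace $\{D\le c\}$ is finite dimensional. It is a direct sum of
irreducible highest weight modules $V(\lambda)$. (The usual Casimir argument
applies at our $q$, since the Drinfeld pairing is nondegenerate \cite{D}.)
We grade $V(\lambda)$ by $\min D=0$ unless another grading is given. Write
$\widehat V$ for the product of the graded pieces of $V$, and $\overline V$
for the Hilbert completion of a unitary module.

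If $M$ is finite dimensional, $M(z)$ is its twist by $e_0\mapsto ze_0$,
$f_0\mapsto z^{-1}f_0$. An \emph{intertwiner} $\Phi:V\to V'\ot M$ means a
$U$-linear map $V\to\widehat V'\ot M$. Then $\Phi(z)=z^D\Phi z^{-D}$ is an
intertwiner for $M(z)$. Powers of a variable always refer to a chosen
logarithm. Taking the highest matrix element identifies the intertwiners
$V(\lambda)\to V(\mu)\ot M$ with
\begin{equation}\label{E:lead}
\{y\in M_{\lambda-\mu}:\ e_i^{\langle\mu,\alpha_i^\vee\rangle+1}y=0
\text{ for all }i,\text{ including }0\};
\end{equation}
see \cite{DJO}.

We write loop weights in the monomials $Y_{i,c}$, $A_{i,c}$ of \cite{FM}.
The Kirillov--Reshetikhin (KR) module $W^i_{s,c}$ with \emph{center} $c$ is
the simple module with highest monomial
$\prod_{j=1}^sY_{i,cq_i^{2j-s-1}}$. For $s=1$ it is called fundamental. We
use the following facts.
\begin{itemize}
\item[(K1)] $x^-_{in}$ maps the generalized loop weight space of a monomial
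$\mathsf m$ into the sum of those of the monomials
$\mathsf mA_{i,c}^{-1}$, $c\in\C^\times$ \cite{MY}.
\item[(K2)] $W^i_{s+1,c}\ot W^i_{s-1,c}$ is simple \cite{H}.
\item[(K3)] The dual of a KR module is a KR module, and the ratio of the two
centers has modulus $q^{\pm h^\vee}$. A tensor product of two fundamental
modules is simple if the ratio $y$ of their centers has
$|y|<q^{h^\vee}$. The image $R^+(y)$ of the universal $R$-matrix on it is
the normalized $R$-matrix times a scalar series which is holomorphic and
nonzero for $|y|<1$ \cite{FM}.
\end{itemize}

\begin{lemma}\label{L:KR}
{\rm(a)} Let $M$ be finite dimensional and generated by a highest loop
weight vector of weight $s\varpi_i$. If $\dim M_{s\varpi_i-\alpha_i}\le1$,
then $M$ is a KR module.

{\rm(b)} $W^i_{s,c}\ot W^i_{s,c'}$ is simple if $q_i^2<|c/c'|<q_i^{-2}$.
\end{lemma}

\begin{proof}
We may assume $s>0$. We use the right-negativity argument of \cite{FM, H}.
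In (a) the highest eigenvalue of $\psi^+_i$ is a rational function of degree
one, so the highest monomial $\mathsf m$ is that of some $W^i_{s,c}$. By
(K1), every other monomial is $\mathsf mA^{-1}_{i,cq_i^s}$ times a product
of $A^{-1}$'s. Among the variables $Y_{j,cv^n}$ occurring in it, those with
the largest $n$ have negative exponents. So $\mathsf m$ is the only dominant
monomial, and $M$ is simple. In (b), the same property holds after
multiplication by the highest monomial of the other factor and by further
$A^{-1}$'s. Again there is only one dominant monomial.
\end{proof}

\begin{lemma}\label{L:unit}
Each $V(\lambda)$ is unitary. For each $i$ there is a center $c$ for which
all the modules $W_s=W^i_{s,c}$ are unitary.
\end{lemma}

\begin{proof}
Over $\mathbb Q(v)$, both $V(\lambda)$ and a suitable $W_1$ have global
bases which are almost orthonormal for an invariant form
\cite{K1, K2, BN}. The change to our $*$ only rescales weight spaces by
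positive numbers. So on each weight space the form is positive for small
$v$. Every specialization at $0<v<1$ is simple, by complete reducibility for
$V(\lambda)$ and by Lemma \ref{L:KR}(a) for $W_1$. The form therefore never
degenerates, and it stays positive.

For larger $s$ we pass to the end of a complementary series, as one does for
Speh representations. Suppose $W_s$ is unitary. The conjugate dual of
$M_y=W_s(y)\ot W_s(y^{-1})$, $y>0$, is $M_{1/y}$. For $q_i<y\le1$ these two
modules are simple and isomorphic. Hence $M_y$ has a nondegenerate invariant
Hermitian form, normalized on the highest vector. It is continuous in $y$
and positive at $y=1$, hence positive throughout.

Let $\chi_y$ be the highest matrix coefficient of $M_y$. Then
$\chi_y(u^*u)\ge0$ for $u\in U$, and by continuity this holds at $y=q_i$ too.
So the simple subquotient of $M_{q_i}$ containing the highest weight is
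unitary. By (K2) it is $W_{s+1}\ot W_{s-1}$. Each factor is its own conjugate
dual, since its string is symmetric about $c$, and so has an invariant
Hermitian form. The product of the two forms is definite, so each is
definite.
\end{proof}

\section{Half-space representations}

Fix a node $k$ and an integer $s\ge0$. Let $W$ be the unitary KR module of
Lemma \ref{L:unit} with \emph{lowest} weight $-s\varpi_k$. Put
\[
\sigma=sd_k,\qquad \sigma_i=\delta_{ik}\sigma,\qquad \varpi=\varpi_k/d_k .
\]
We call $\sigma$ the level of $W$. It is fractional exactly when $\alpha_k$
is short and $r\nmid s$. This is the non-perfect case.

Let $|z_1|=|z_2|=1$ and $x=z_2/z_1$. By Lemma \ref{L:KR}(b) there is a unique
isomorphism
\[
\check R(x):W(z_1)\ot W(z_2)\to W(z_2)\ot W(z_1)
\]
fixing the product of highest vectors, and hence the product of lowest
vectors. It is unitary and $\check R(1)=1$. So $h=\check R'(1)$ is Hermitian.
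The antiferromagnetic spin chain has a copy of $W$ at each site $m\in\Z$,
numbered from right to left. Its Hamiltonian is $H=\sum_mh_m$, where $h_m$
is $h$ acting at the sites $m+1,m$. A state $\omega$ on the algebra of local
operators is a \emph{ground state} if $\omega(A^*[H,A])\ge0$ for all local
$A$.

For a real, exponentially decreasing sequence $\kappa=(\kappa_n)_{n\ge0}$
put
\[
g_\kappa(x)=x^{-\kappa_0}
\exp\Big(-\sum_{n>0}\frac{\kappa_n}n(x^n-x^{-n})\Big).
\]

\begin{definition}
A \emph{half-space representation} for $W$, of level $\ell$ and with
exponents $\kappa$, consists of unitary positive energy modules $\cH_m$ of
level $\ell$ with gradings $D_m$, intertwiners
$\Phi_m:\cH_m\to\cH_{m+1}\ot W$, and density matrices $\rho_m$ on
$\overline\cH_m$, for $m\in\Z$, such that:
\begin{itemize}
\item[(H1)] $\Phi_m$ extends to a unitary map of $\overline\cH_m$ onto
$\overline\cH_{m+1}\ot W$;
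\item[(H2)] for $|z_1|=|z_2|=1$ and $x=z_2/z_1$,
\[
\check R(x)\Phi_{m+1}(z_1)\Phi_m(z_2)
=g_\kappa(x)\Phi_{m+1}(z_2)\Phi_m(z_1);
\]
\item[(H3)] $\rho_m$ commutes with $D_m$, $\rho_mu=S^2(u)\rho_m$ for
$u\in U$, and $\tr_W(\Phi_m\rho_m\Phi_m^*)=\rho_{m+1}$;
\item[(H4)] $D_m\ge-C$ and $\tr(\rho_mD_m^2)\le C$, with $C$ independent of
$m$.
\end{itemize}
\end{definition}

Suppose $r>1$. The short simple roots generate a subalgebra $\g_{\rm s}$,
which is $\mathfrak{sl}_2$, $\mathfrak{sl}_n$, $\mathfrak{sl}_3$,
$\mathfrak{sl}_2$ for $B_n$, $C_n$, $F_4$, $G_2$ respectively. Its currents
satisfy the relations of $U_v(\widehat\g_{\rm s})$, and level one for $\g$
is level $r$ for $\g_{\rm s}$.

For any $\g$, let $G_n$ be the $(k,k)$ entry of the inverse of the matrix
$([b_{ij}n])$. If $\alpha_k$ is short, define $G_n^{\rm s}$ in the same way
from the submatrix of short nodes.

\begin{theorem}\label{T:main}
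Let $\g$, $k$, $s\ge1$ and $0<q<1$ be arbitrary, and let $\theta$ be the
fractional part of $\sigma$. Put
\begin{equation}\label{E:kappa}
\kappa_n=q^{\sigma n}[\sigma n]\,G_n
-\frac{[\theta n][(1-\theta)n]}{[n]}\,(G_n-G^{\rm s}_n),
\end{equation}
where the second term is absent if $\theta=0$, and $\kappa_0$ is the limit
as $n\to0$.

{\rm(i)} $W$ has a half-space representation of level $\lceil\sigma\rceil$
with exponents $\kappa$. It is constructed explicitly in \S\ref{S:constr}.

{\rm(ii)} For an operator $A$ on the sites $n,\dots,m$, put
\begin{equation}\label{E:trace}
\omega(A)=\tr\big(\rho_m\,\Phi_m^*\cdots\Phi_n^*\,(1\ot A)\,
\Phi_n\cdots\Phi_m\big).
\end{equation}
This defines a ground state $\omega$ of $H$.

{\rm(iii)} The energy per site is
\[
\lim_{N\to\infty}\frac1N\,\omega\Big(\sum_{m=1}^Nh_m\Big)
=\lim_{N\to\infty}\frac1N\min\operatorname{spec}\sum_{m=1}^Nh_m
=-\kappa_0-2\sum_{n>0}\kappa_n .
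\]
\end{theorem}

For $\g=\mathfrak{sl}_2$ and $s=1$ we get $\kappa_n=q^{2n}/(1+q^{2n})$, which
gives the familiar energy of the XXZ chain. For the seven dimensional module
of $U_q(G_2^{(1)})$ we have $\sigma=1/3$. By the spectral decomposition in
\cite{Ku},
\[
h=-\epsilon_2P_{14}-\epsilon_8P_7-(\epsilon_2+\epsilon_{12})P_1,\qquad
\epsilon_n=\frac{1+v^n}{1-v^n},
\]
where $P_d$ projects onto the component of dimension $d$ in $W\ot W$. The
energy per site is
\[
-1-2\sum_{n>0}\frac{v^{2n}-v^{4n}+v^{8n}}{1-v^{4n}+v^{8n}} .
\]
In this case $\cH_m$ is the sum of the two irreducible level one modules,
each tensored with a multiplicity space of a product of a level one and a
level two module of $U_v(\widehat{\mathfrak{sl}}_2)$.

\section{Proof of the Theorem}

Throughout we assume $0\le\sigma\le\ell$.

\subsection{Intertwiners as Hilbert space operators}

Let $M$ be unitary and finite dimensional. A Chevalley generator acts on
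$\widehat V\ot M$ as a sum of at most two $D$-homogeneous operators, and
when there are two, one is bounded on vectors of any fixed weight. It can
therefore be moved across the inner product of two square summable weight
vectors, provided their images are square summable. Hence products of
bounded intertwiners and their adjoints are again $U$-linear. In particular
Schur's lemma applies to them.

Let $E_{\lambda\mu}$ be the space of intertwiners
$V(\lambda)\to V(\mu)\ot W$. Let $\rho_\lambda$ be the density matrix on
$V(\lambda)$ which is proportional to $q^{2\sum n_id_i}$ on the affine weight
$\lambda-\sum n_i\alpha_i$. It exists because weight multiplicities grow
subexponentially, and it satisfies $\rho_\lambda u=S^2(u)\rho_\lambda$.

\begin{lemma}\label{L:hilb}
{\rm(a)} Every $\Phi\in E_{\lambda\mu}$ is bounded, so $\Phi'^*\Phi\in\C$
defines an inner product on $E_{\lambda\mu}$. Matrix elements of a product
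of two intertwiners, for twists of $W$ or $W^*$, converge near the disc
$|x|\le q^{-h^\vee}$. Here $x$ is the center belonging to the right operator
divided by that belonging to the left one.

{\rm(b)} If $E_{\mu\nu}\ne0$ for some $\nu$, then evaluation
\[
J:\bigoplus_\lambda E_{\lambda\mu}\ot\overline{V(\lambda)}
\longrightarrow\overline{V(\mu)}\ot W
\]
is unitary.

{\rm(c)} For $\Phi\in E_{\lambda\mu}$ and $\Phi'\in E_{\lambda\mu'}$, the
operator $\tr_W(\Phi\rho_\lambda\Phi'^*)$ is $(\Phi'^*\Phi)\rho_\mu$ if
$\mu=\mu'$, and is zero otherwise.
\end{lemma}

\begin{proof}
The case $s=0$ is trivial, so let $s>0$.

(a) The highest matrix element $F(x)$ of a product is a power series. It
satisfies the $q$-KZ equation (\cite{FR}, \cite[Appendix 1]{I})
\[
F(px)=C_1R^+(px)C_2F(x),\qquad p=q^{2(\ell+h^\vee)},
\]
with constant invertible matrices $C_1,C_2$. Fusion and (K3) show that
$R^+(y)^{\pm1}$ is holomorphic for $|y|<q^{h^\vee+2\sigma-2d_k}$. Since
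$p<1$, the recursion for the coefficients makes $F$ converge near $0$. The
equation then continues it to $|px|<q^{h^\vee+2\sigma-2d_k}$. This disc
contains $|x|\le q^{-h^\vee}$ because $\sigma\le\ell$. The other matrix
elements are Laurent polynomial combinations of the components of $F$.

The formal adjoint of $\Phi$ can be written
$\Phi^*=(1\ot\mathrm{ev})(\Psi\ot1)$, with an intertwiner
$\Psi:V(\mu)\to V(\lambda)\ot W^*$. Every such $\Psi$ arises in this way. By
(K3), the product $\Psi\Phi$ converges. So $\Phi y$ is square summable for
every $y\in V(\lambda)$, and $\Phi^*\Phi$ is a scalar.

(b) By Schur's lemma $J$ is an isometry, and we must show that it is onto.
Let $\Phi^e$ run through orthonormal bases of the spaces $E_{\lambda\mu}$,
and let $\Psi^e$ correspond to $\Phi^{e*}$. For $e,f$ with the same
$\lambda$ put
\[
X_{ef}(z)=\Phi^e\Psi^f(z):V(\mu)\to V(\mu)\ot W\ot W^*(z).
\]

We claim that over $\C((z))$ these span all such intertwiners $X$. The
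coefficients of $X$ give a homomorphism
$V(\mu)\ot N\to\widehat{V(\mu)}\ot W$, where $N$ is the graded dual of
$W^*[z^{\pm1}]$. Let $y_\mu$ be the highest vector. The components of
$Xy_\mu$ are obtained from the leading one by the $e_i$, so their orders in
$z$ are bounded below. Also $y_\mu\ot N$ generates $V(\mu)\ot N$ under the
$f_i$. The homomorphism therefore kills all vectors of sufficiently low
degree, and so factors through a positive energy module. Hence
$X=\sum_e\Phi^eX_e$ with intertwiners $X_e:V(\mu)\to V(\lambda)\ot W^*(z)$.
By \eqref{E:lead}, each $X_e$ is a $\C((z))$-combination of the $\Psi^f(z)$.
This proves the claim.

By (a), the $X_{ef}$ are holomorphic at $z=1$. There they correspond to the
matrix units $\Phi^e\Phi^{f*}$, which are linearly independent. The
conditions \eqref{E:lead} are linear equations over $\C[z]$. So the
$X_{ef}(z)$ form a basis of the intertwiners for all $z\ne1$ near $1$.

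Now take an isometry $\Phi\in E_{\mu\nu}$ and let $\Psi$ correspond to
$\Phi^*$. Let $R(z):W^*(z)\ot W\to W\ot W^*(z)$ be the rational $R$-matrix,
scaled to be regular and nonzero at $z=1$. By Lemma \ref{L:KR}(b),
\[
\Hom_U(W^*\ot W,W\ot W^*)\cong\operatorname{End}_U(W\ot W)=\C,
\]
so we may assume $R(1)=\mathrm{coev}\circ\mathrm{ev}$. Write
$R(z)\Psi(z)\Phi=\sum c_{ef}(z)X_{ef}(z)$. The $c_{ef}$ are regular at $1$
by linear independence. At $z=1$ the identity becomes
$\Phi^*\Phi\ot1_W=\sum c_{ef}(1)\Phi^e\Phi^{f*}$. Its left side is the
identity, so $J$ is onto.

(c) The operator $X=\Phi\rho_\lambda\Phi'^*$ satisfies
$X\Delta(u)=\Delta(S^2u)X$. For $u=e_i$ or $K_if_i$ we have
$\Delta u=u\ot1+K_i\ot u$ and $S^2u=K_i^{-1}uK_i$. The two terms coming from
$K_i\ot u$ have equal partial traces, because $\tr_W(X(1\ot u))$ has the
weight of $u$. Thus $(\tr_WX)u=S^2(u)\tr_WX$. Now apply Schur's lemma and
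compare traces.
\end{proof}

\subsection{Primary fields}

As in \cite{JM}, we describe an intertwiner by one extremal component. A
linear map $\phi:V\to\widehat V'$ raising weights by $\sigma\varpi$ is a
\emph{primary field of type $\sigma$} if $\phi(z)=z^D\phi z^{-D}$ satisfies
\begin{gather}
[x_i^+(w),\phi(z)]=0,\qquad
[a_{in},\phi(z)]=\frac{[\sigma_in]}n\gamma^{|n|/2}z^n\phi(z),\label{E:P1}\\
[x_i^-(w),\phi(z)]=0\quad(i\ne k),\label{E:P2}\\
(w-q^\sigma z)x_k^-(w)\phi(z)=(q^\sigma w-z)\phi(z)x_k^-(w).\label{E:P3}
\end{gather}
Let $\xi$ be the coordinate on $W$ of the lowest weight vector.

\begin{lemma}\label{L:prim}
There is a constant $c\ne0$, depending only on $W$, such that
$\phi(c)=(1\ot\xi)\Phi$ defines a bijection between intertwiners
$\Phi:V\to V'\ot W$ and primary fields of type $\sigma$.
\end{lemma}

\begin{proof}
Under the currents of the node $k$, the lowest vector of $W$ generates an
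evaluation module. Hence, for some $c\ne0$,
\begin{gather}
\xi x^+_{in}=0,\qquad \xi K_i=q^{-\sigma_i}\xi,\qquad
\xi a_{in}=-\frac{[\sigma_in]}nc^n\xi,\label{E:xi1}\\
\xi f_i=0\quad(i\ne0,k),\qquad
\xi(cx^-_{k0}-q^\sigma x^-_{k1})=0.\label{E:xi2}
\end{gather}
Give $\Hom_\C(V,\widehat V')$ the right action
$\varphi\tl u=\sum S(u_{(1)})\varphi u_{(2)}$. It has level zero, and
$\varphi u=\sum u_{(1)}(\varphi\tl u_{(2)})$. An intertwiner is the same as a
map of right modules from the linear dual of $W$ to this space.

By \eqref{E:cop}, $\varphi=\phi(c)$ satisfies \eqref{E:xi1} in place of $\xi$
if and only if it has the stated weight and \eqref{E:P1} holds. In that case
\eqref{E:cop} also gives $\varphi\tl f_i=[\varphi,f_i]$ for $i\ne0,k$, and
\[
\varphi\tl(cx^-_{k0}-q^\sigma x^-_{k1})
=(x^-_{k1}-q^\sigma cx^-_{k0})\varphi-\varphi(q^\sigma x^-_{k1}-cx^-_{k0}).
\]
So \eqref{E:xi2} for $\varphi$ is the coefficient of $w^0$ in
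\eqref{E:P2}--\eqref{E:P3}. Commutators with the $a_{in}$ produce all other
coefficients from this one. Thus $\phi$ is primary if and only if $\varphi$
satisfies \eqref{E:xi1}--\eqref{E:xi2}.

Since $\xi$ generates the dual of $W$, it remains to show that for such a
$\varphi\ne0$ the module $\varphi\tl U$ is simple and finite dimensional.
Under $U_q(\g)$ the space $\Hom_\C(V,\widehat V')$ is a product of finite
dimensional modules. Hence $\varphi\tl f_k^{s+1}=0$. At level zero there is
an anti-automorphism
\[
x^\pm_{in}\mapsto x^\pm_{i,-n},\qquad a_{in}\mapsto-a_{i,-n},\qquad
K_i\mapsto K_i^{-1}.
\]
It turns $\varphi\tl U$ into an integrable highest loop weight module of
weight $s\varpi_k$. Such a module is finite dimensional \cite{CP}. By
\eqref{E:xi2} and the action of $a_{k,\pm1}$, all the vectors
$\varphi\tl x^-_{kn}$ are proportional. Lemma \ref{L:KR}(a) now applies.
\end{proof}

\subsection{Two operations on quantum $Z$-algebras}

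We remove the Heisenberg algebra as in \cite{J2}. A positive energy module
is $V=\mathcal F\ot\Omega$, where $\mathcal F$ is the Fock space of the
$a_{in}$ and $\Omega=\bigoplus_{\beta\in P}\Omega_\beta$ is the vacuum space.
Put $L=D-(\beta|\beta)/2\ell$ on $\Omega_\beta$. For $n>0$ let $a^\vee_{\pm n}$
be the combination of the $a_{j,\pm n}$ given by the $k$th row of
$([b_{ij}n])^{-1}$. Define
\begin{align*}
\mathcal E_i^\pm(w)&=
\exp\Big(\pm\sum_{n>0}\frac{\gamma^{\mp n/2}}{[\ell n]}a_{i,-n}w^n\Big)
\exp\Big(\mp\sum_{n>0}\frac{\gamma^{\mp n/2}}{[\ell n]}a_{in}w^{-n}\Big),\\
\mathcal E_\sigma(z)&=
\exp\Big(\sum_{n>0}\frac{[\sigma n]\gamma^{n/2}}{[\ell n]}a^\vee_{-n}z^n\Big)
\exp\Big(-\sum_{n>0}\frac{[\sigma n]\gamma^{n/2}}{[\ell n]}a^\vee_nz^{-n}\Big).
\end{align*}
The commutation relations with the $a_{in}$ say exactly that, on
$\mathcal F\ot\Omega_\beta$,
\begin{equation}\label{E:strip}
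\begin{aligned}
x_i^\pm(w)&=\mathcal E_i^\pm(w)\ot Z_i^\pm(w)\,
w^{(d_i\pm(\alpha_i|\beta))/\ell},\\
\phi(z)&=\mathcal E_\sigma(z)\ot\zeta(z)\,
z^{(\sigma\varpi|\beta+\sigma\varpi/2)/\ell}.
\end{aligned}
\end{equation}
The dependence of $Z_i^\pm$ and $\zeta$ on their variable is given by
conjugation with $w^L$ and $z^L$.

Put
\[
(z-w)_c=z^{c/\ell}
\exp\Big(-\sum_{n>0}\frac{[cn]}{n[\ell n]}\Big(\frac wz\Big)^n\Big),
\qquad
\delta_\beta(y)=y^{(\alpha_i|\beta)/\ell}\delta(y).
\]
Normal ordering, together with the identity
$q^{\pm b}[\ell]+q^{\mp\ell}[b]=[\ell+b]$, turns
\eqref{E:quad}--\eqref{E:comm} into the equivalent relations
\begin{gather}
(z-w)_{\ell+b_{ij}}Z_i^\pm(z)Z_j^\pm(w)
=-(w-z)_{\ell+b_{ij}}Z_j^\pm(w)Z_i^\pm(z),\label{E:Z1}\\
\begin{split}
&(z-w)_{-b_{ij}}Z_i^+(z)Z_j^-(w)-(w-z)_{-b_{ij}}Z_j^-(w)Z_i^+(z)\\
&\qquad=\delta_{ij}(zw)^{-d_i/\ell}\,
\frac{\delta_\beta(\gamma w/z)-\delta_\beta(w/\gamma z)}{q_i-q_i^{-1}}
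\qquad\text{on }\Omega_\beta .
\end{split}\label{E:Z2}
\end{gather}
In the same way, $\phi$ is primary if and only if $\zeta$ commutes with
$Z_i^\pm$ for $i\ne k$ and
\begin{equation}\label{E:Z3}
\begin{aligned}
(w-z)_\sigma Z_k^+(w)\zeta(z)&=(z-w)_\sigma\zeta(z)Z_k^+(w),\\
(w-z)_{\ell-\sigma}Z_k^-(w)\zeta(z)&=-(z-w)_{\ell-\sigma}\zeta(z)Z_k^-(w).
\end{aligned}
\end{equation}

Conversely, suppose we are given $(\Omega,L,Z_i^\pm)$ satisfying
\eqref{E:Z1}--\eqref{E:Z2}. Assume that $L$ is bounded below, that each
$\Omega_\beta\cap\{L\le c\}$ is finite dimensional, and that the currents
\eqref{E:strip} contain only integral powers of $w$. Then
$\mathcal F\ot\Omega$ is a positive energy module. Indeed, its graded pieces
are finite dimensional, so the zero modes satisfy the Serre relations by
$U_{q_i}(\mathfrak{sl}_2)$ theory. Commutators with combinations of the
$a_{jn}$ multiply the generating series of a Serre relation by power sums in
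the variables of any one color. This gives all its other coefficients; the
argument is taken from \cite{N}. Integrability follows from the bound
$D\ge(\beta|\beta)/2\ell-\text{const}$.

We can now define two families of functors $T_m$, $m\in\Z$.

\smallskip
\noindent\emph{Reflection.}
Let $T_m\Omega$ be $\Omega$ with the same $L$. Give $\Omega_\beta$ the new
weight $m\ell\varpi-\beta$, and use the operators
\[
\widetilde Z_i^\pm=(-1)^{m\delta_{ik}}Z_i^\mp .
\]
Relation \eqref{E:Z1} is unchanged. Relation \eqref{E:Z2} follows by
interchanging $z$ and $w$, since $(\alpha_i|\varpi)\in\Z$. So $T_m$ is an
equivalence of the category of positive energy modules of level $\ell$. The
two lines of \eqref{E:Z3} are interchanged, with their signs corrected by
$(-1)^m$. Thus $\zeta:\Omega\to\Omega'$ is primary of type $\sigma$ if and
only if the same $\zeta:T_m\Omega\to T_{m+1}\Omega'$ is primary of type
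$\ell-\sigma$.

\smallskip
\noindent\emph{Induction.}
Let $\ell=1$ and let $\alpha_k$ be short. Number the nodes along the Dynkin
diagram so that $1,\dots,p'$ are the long ones. Write
$Q=Q_{\rm l}\oplus Q_{\rm s}$ for the lattices spanned by the long and the
short simple roots. For short nodes, the relations
\eqref{E:Z1}--\eqref{E:Z3} are precisely those of $U_v(\widehat\g_{\rm s})$
at level $r$, with primary fields of type $r\sigma$.

Choose a coset $\pi_0\in P/Q_{\rm s}$ and put $\pi_m=\pi_0+m\sigma\varpi$.
Restriction identifies $\pi_m$ with a coset of $Q_{\rm s}$ in the weight
lattice of $\g_{\rm s}$, and any such coset can be obtained from some
$\pi_0$. Let $\Omega$ come from a level $r$ module of
$U_v(\widehat\g_{\rm s})$ with weights in $\pi_m$. Put
\[
T_m\Omega=\Omega\ot\C[Q_{\rm l}],\qquad
\widetilde Z_i^\pm(w)=
\begin{cases}
1\ot e^{\pm\alpha_i}\varepsilon_i&(i\le p'),\\
Z_i^\pm(w)\ot\varepsilon_i&(i>p').
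\end{cases}
\]
Here $\varepsilon_i$ acts on $e^{\sum\nu_j\alpha_j}$ by $(-1)^{\nu_{i-1}}$ if
$2\le i\le p'+1$, and by $1$ otherwise. Weights are added, and $L$ acts as
$L\ot1$.

For a long node $i$ we have $b_{ij}\in\{2,-1,0\}$, and at level one
\begin{gather*}
(z-w)_0=1,\qquad(z-w)_1=z-w,\qquad
(z-w)_{-2}=\frac1{(z-qw)(z-q^{-1}w)},\\
(z-w)_3=(z-q^2w)(z-w)(z-q^{-2}w).
\end{gather*}
So \eqref{E:Z1}--\eqref{E:Z2} hold for $j=i$. For $j\ne i$ they say that the
operators anticommute if $i$ and $j$ are adjacent, and commute otherwise.
The signs $\varepsilon_i$ ensure this. Thus $T_m\Omega$ defines a level one
module of $U$ with weights in $\pi_m+Q$.

On any integrable level one module, the operators $Z_i^\pm$ of a long node
are constant and mutually inverse. This is the realization \cite{FJ} applied
to the corresponding $U_q(\widehat{\mathfrak{sl}}_2)$. Hence $T_m$ is an
equivalence onto the level one positive energy modules with weights in
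$\pi_m+Q$. Its inverse takes the part of the vacuum space with weights in
$\pi_m$. Primary fields commute with the long $Z$-operators. So the primary
fields $T_m\Omega\to T_{m+1}\Omega'$ are exactly the operators $\zeta\ot1$
with $\zeta$ primary for $\g_{\rm s}$.

\subsection{Transfer of half-space representations}

By \eqref{E:strip}, a product $\phi'(z_1)\phi(z_2)$ of primary fields equals
$\zeta'(z_1)\zeta(z_2)$ times an expression symmetric in $z_1,z_2$, times
\begin{equation}\label{E:eta}
z_1^{\eta_0}\exp\Big(-\sum_{n>0}\frac{\eta_n}nx^n\Big),\qquad
\eta_n=q^{\ell n}\frac{[\sigma n]^2}{[\ell n]}G_n .
\end{equation}
Here $x=z_2/z_1$ and $\eta_0$ is the limit as $n\to0$. For $i\ne j$ we have
$|b_{ij}|<d_i+d_j$, so the matrix $(q^{(d_i+d_j)n}[b_{ij}n])$ tends to a
nonzero scalar as $n\to\infty$. Hence $\eta_n=O(q^{2d_kn})$.

\begin{lemma}\label{L:transfer}
Let $T_m$ be the reflection or the induction. Let $\eta$ and
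$\widetilde\eta$ be the sequences \eqref{E:eta} before and after the
operation. If the modules $\cH_m$ carry a half-space representation with
exponents $\kappa$, then the modules $T_m\cH_m$ carry one, for the new KR
module, with exponents $\kappa+\widetilde\eta-\eta$.
\end{lemma}

\begin{proof}
We first pass to multiplicity spaces, as is done for face models in
\cite{DJO, JMO}. Write
\[
\cH_m=\bigoplus_\lambda V(\lambda)\ot M_{m\lambda},\qquad
\rho_m=\bigoplus_\lambda\rho_\lambda\ot\varsigma_{m\lambda}.
\]
Every $V(\mu)$ that occurs satisfies the hypothesis of Lemma
\ref{L:hilb}(b), by (H1). So $\Phi_m$ is the composite of $J$ with unitary
maps
\[
\Gamma_m:\overline M_{m\lambda}\to
\bigoplus_\mu E_{\lambda\mu}\ot\overline M_{m+1,\mu}.
\]
Let $\Gamma_m^e$ be their components in orthonormal bases of the
$E_{\lambda\mu}$. By Lemma \ref{L:hilb}(c), the last condition of (H3) says
\begin{equation}\label{E:face1}
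\sum_\lambda\sum_{e}\Gamma^e_m\,\varsigma_{m\lambda}\,\Gamma_m^{e*}
=\varsigma_{m+1,\mu}.
\end{equation}

Let $V(\nu)$ occur in $\cH_{m+2}$ and put
$\mathcal P_{\lambda\nu}=\bigoplus_\mu E_{\lambda\mu}\ot E_{\mu\nu}$. Apply
Lemma \ref{L:hilb}(b) twice. For $|z_1|=|z_2|=1$, the products
$\Phi'(z_1)\Phi(z_2)$ give a unitary map
\[
J(z_1,z_2):\bigoplus_\lambda\mathcal P_{\lambda\nu}\ot\overline{V(\lambda)}
\to\overline{V(\nu)}\ot W(z_1)\ot W(z_2).
\]
By Schur's lemma, $\check R(x)J(z_1,z_2)=J(z_2,z_1)B(x)$ for unitary
operators $B(x)$ on the finite dimensional spaces $\mathcal P_{\lambda\nu}$.
Condition (H2) says
\begin{equation}\label{E:face2}
B(x)\Gamma_{m+1}(z_1)\Gamma_m(z_2)
=g_\kappa(x)\Gamma_{m+1}(z_2)\Gamma_m(z_1).
\end{equation}

The module $W(z_2)\ot W(z_1)$ is simple. So $B(x)$ is determined by the
$\xi\ot\xi$ component of its defining identity. By Lemma \ref{L:prim} and
\eqref{E:eta}, this component is equivalent to
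\begin{equation}\label{E:face3}
g_\eta(x)\,\zeta^f(z_1)\zeta^e(z_2)
=\sum_{e',f'}B(x)^{e'f'}_{ef}\,\zeta^{f'}(z_2)\zeta^{e'}(z_1).
\end{equation}
All these products converge at $|x|=1$, by Lemma \ref{L:hilb}(a) and the
decay of $\eta_n$.

Now apply $T_m$. Each $T_mV(\lambda)$ is irreducible. Give it the grading it
inherits and an invariant inner product. The bijections of primary fields
and Lemma \ref{L:prim} give linear isomorphisms
$t_m:E_{\lambda\mu}\to\widetilde E_{\lambda\mu}$ onto the new spaces of
intertwiners from $T_mV(\lambda)$ to $T_{m+1}V(\mu)$. Every irreducible
module with a nonzero intertwiner to $T_{m+1}V(\mu)$ is some $T_mV(\lambda)$;
for the induction this follows from its weights. Lemma \ref{L:hilb}(b)
applies to the new modules too, and defines unitary operators
$\widetilde B(x)$. The fields $\zeta$ have not changed. So \eqref{E:face3}
gives
\[
\widetilde B(x)\,\mathsf N=g_{\widetilde\eta-\eta}(x)\,\mathsf N\,B(x),
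\qquad \mathsf N=\bigoplus_\mu t_m\ot t_{m+1}.
\]

The maps $t_m$ need not be isometric. But $B$ and $\widetilde B$ are unitary
and $|g_{\widetilde\eta-\eta}|=1$, so $\mathsf N^*\mathsf N$ commutes with
$B(x)$. The identity therefore remains true when each $t_m$ is replaced by
the unitary factor $u_m$ of its polar decomposition. On
$T_m\cH_m=\bigoplus_\lambda T_mV(\lambda)\ot M_{m\lambda}$, define the vertex
operators by the maps $(u_m\ot1)\Gamma_m$, and define the density matrices
with the same $\varsigma_{m\lambda}$. Then (H1) and \eqref{E:face1} hold, and
\eqref{E:face2} holds with the stated exponents.

Finally, $T_m$ preserves $\inf L$. The number $\min D-\inf L$ depends only on
the isomorphism class of an irreducible module, and there are finitely many
classes at a given level. So the lowest degrees of the $T_mV(\lambda)$ are
bounded in $m$, and (H4) is preserved.
\end{proof}

\subsection{The construction}\label{S:constr}

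Write $(\g,\ell,\sigma)$ for a half-space representation of level $\ell$ for
the KR module of level $\sigma$ at the node $k$. There is a trivial one of
type $(\g,\ell,0)$, with $\cH_m=V(\lambda)$, $\Phi_m=1$,
$\rho_m=\rho_\lambda$ and $\kappa=0$. We can also raise the level without
changing $W$ or $\kappa$, by passing to
\[
V(\lambda')\ot\cH_m,\qquad 1\ot\Phi_m,\qquad\rho_{\lambda'}\ot\rho_m .
\]

If $\sigma$ is an integer, reflect $(\g,\sigma,0)$. Lemma \ref{L:transfer}
gives $(\g,\sigma,\sigma)$ with $\kappa_n=q^{\sigma n}[\sigma n]G_n$.

If $\sigma$ is fractional, put $\ell=\lceil\sigma\rceil$,
$\tau=\ell-\sigma=1-\theta$ and $j=r\tau$. We proceed as follows:
\begin{multline*}
(\g_{\rm s},j,0)\xrightarrow{\ \text{reflect}\ }(\g_{\rm s},j,j)
\xrightarrow{\ \text{raise}\ }(\g_{\rm s},r,j)
\xrightarrow{\ \text{induce}\ }(\g,1,\tau)\\
\xrightarrow{\ \text{raise}\ }(\g,\ell,\tau)
\xrightarrow{\ \text{reflect}\ }(\g,\ell,\sigma).
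\end{multline*}
The fourth arrow is omitted if $\ell=1$. Just before the induction, $\cH_m$
is a product of two irreducible modules. So its weights lie in a single
coset, and these cosets have the required form $\pi_m$.

By Lemma \ref{L:transfer}, the first, third and fifth arrows contribute to
$\kappa_n$ the terms
\[
q^{\tau n}[\tau n]G_n^{\rm s},\qquad
q^n\frac{[\tau n]^2}{[n]}(G_n-G_n^{\rm s}),\qquad
q^{\ell n}\frac{[\sigma n]^2-[\tau n]^2}{[\ell n]}G_n .
\]
The last of these equals $(q^{\sigma n}[\sigma n]-q^{\tau n}[\tau n])G_n$.
Since $q^{\tau n}[n]-q^n[\tau n]=[\theta n]$, the sum is \eqref{E:kappa}.
This proves (i).

\subsection{The ground state}

By (H1) and (H3), the right side of \eqref{E:trace} does not change when the
interval is enlarged. So $\omega$ is a state. We show that $D_m$ acts on
local operators as the lattice boost, as expected from corner transfer
matrices \cite{T}.

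Use the vertex operators to identify $\overline\cH_m$ with
$\overline\cH_n\ot W^{\ot(n-m)}$ for all $n\ge m$. Put
$U_j=e^{itD_{j+1}}e^{-itD_j}$, and let $\check R_j$ be $\check R(e^{it})$ at
the sites $j+1,j$. Then (H2), with $z_1=1$ and $z_2=e^{it}$, reads
\begin{equation}\label{E:boost}
\check R_jU_j=g_\kappa(e^{it})\,U_{j+1}.
\end{equation}
So $U_j$ is a scalar multiple of
$\check R_j^{-1}\cdots\check R_{n-1}^{-1}U_n$. Let $A$ be a local operator on
sites $\ge m$. It commutes with $U_n$ for large $n$. Hence, in norm,
\[
U_jAU_j^{-1}=A-it\sum_{l\ge j}[h_l,A]+O(t^2).
\]
Now write $e^{-itD_m}=e^{-itD_n}U_{n-1}\cdots U_m$. Take $n$ so large that
$e^{-itD_n}$ commutes with $A$ and with all $[h_l,A]$. Then
$e^{-itD_m}Ae^{itD_m}$ is norm differentiable at $t=0$. So $A$ preserves the
domain of $D_m$, and
\begin{equation}\label{E:DA}
[D_m,A]=\sum_{l\ge m}(l-m+1)[h_l,A].
\end{equation}

Let $y$ be a unit eigenvector of $D_m$ with eigenvalue $d$. By (H4),
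\[
\langle y,A^*[D_m,A]y\rangle=\langle Ay,(D_m-d)Ay\rangle\ge-(d+C)\|A\|^2 .
\]
Average over a common eigenbasis of $D_m$ and $\rho_m$. By \eqref{E:DA} and
(H4), the real numbers
\[
\sum_{l\ge m}(l-m+1)\,\omega(A^*[h_l,A])
\]
are bounded below uniformly in $m$. Divide by $|m|$ and let $m\to-\infty$.
This gives $\omega(A^*[H,A])\ge0$ and proves (ii).

Next take the expectation of \eqref{E:boost} in $\rho_j$ and differentiate
at $t=0$. The second moments in (H4) justify this. With
$\bar d_j=\tr(\rho_jD_j)$ we obtain
\[
\omega(h_j)=g_\kappa'(1)+\bar d_j-2\bar d_{j+1}+\bar d_{j+2}.
\]
The $\bar d_j$ are bounded, so
$\omega(\sum_{j=1}^Nh_j)=Ng'_\kappa(1)+O(1)$, and
$g_\kappa'(1)=-\kappa_0-2\sum_{n>0}\kappa_n$. A ground state minimizes the
energy under changes of the state in a finite interval
\cite[Theorem 6.2.52]{BR}. So $\omega(\sum_{j=1}^Nh_j)$ exceeds the lowest
eigenvalue of this sum by at most $4\|h\|$. This proves (iii) and completes
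the proof of Theorem \ref{T:main}. \qed

\medskip
At fractional level our density matrix involves two different temperatures.
For the seven dimensional module of $U_q(G_2^{(1)})$, the degree enters as
$v^{24D}$ on the level one modules and as $v^{4D}$ on the multiplicity
spaces. This is consistent with the two sound velocities found in \cite{M}
for the isotropic chain. We have not shown that $\omega$ is pure or has a
spectral gap, nor that the choices of highest weights in \S\ref{S:constr}
give all ground states.

\end{document}
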